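\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.3cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\Prob}{\mathbf P}
\newcommand{\E}{\mathbf E}
\newcommand{\e}{\varepsilon}
\newcommand{\PC}{\mathrm{PC}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\tr}{\operatorname{tr}}

\title{Statistics of multipliers for endomorphisms of projective space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
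We count periodic orbits of a holomorphic endomorphism of $\PP^k$, $k\ge2$, under constraints on all $k$ eigenvalues of their multipliers. For almost every map of a given degree, we show that the Lyapunov exponents of the equilibrium measure are distinct, that the logarithms of the moduli of the eigenvalues obey a non-degenerate $k$-dimensional local limit theorem, and that their arguments are jointly equidistributed. No hyperbolicity is assumed.
\end{abstract}
\maketitle

\section{Introduction}

The periodic orbits of a chaotic system should behave like a random sample from its measure of maximal entropy, and much of the theory of orbit counting aims to make this precise. For a holomorphic map, the natural quantity to sample is the multiplier. In one variable this is a complex number, and for hyperbolic maps its distribution is known in detail. In several variables it is a matrix, and its eigenvalues are no longer products of a fixed function along the orbit. This paper finds their joint distribution for typical endomorphisms of projective space.

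We first recall the one-dimensional picture. Take a hyperbolic rational map of degree $d$ whose Julia set does not lie in a circle. Write $\mathcal P_n$ for its primitive periodic orbits of period $n$, $\lambda(\tau)$ for the multiplier of $\tau$, and $\hat\lambda(\tau)=\lambda(\tau)/|\lambda(\tau)|$ for the holonomy. Ordering orbits by $|\lambda(\tau)|$, Oh and Winter \cite{OW} proved a prime orbit theorem with a power saving and showed that the holonomies equidistribute. Sharp and Stylianou \cite{SS} ordered orbits by period. If $\chi$ is the Lyapunov exponent of the measure of maximal entropy, $I$ is an interval and $S$ is an arc, their theorem gives
\begin{equation}\label{ss}
\#\{\tau\in\mathcal P_n:\log|\lambda(\tau)|-n\chi\in I,\ \hat\lambda(\tau)\in S\}\sim\frac{\ell(I)\nu(S)}{\sigma\sqrt{2\pi}}\,\frac{d^n}{n^{3/2}}
\end{equation}
for some $\sigma>0$. Here and below, $\ell$ is Lebesgue measure and $\nu$ is normalised Haar measure.

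Now let $f$ be a holomorphic endomorphism of $\PP^k=\PP^k(\C)$, given by $k+1$ homogeneous polynomials of degree $d\ge2$. Let $\chi_1\le\dots\le\chi_k$ be the Lyapunov exponents of its equilibrium measure, and put $\chi=(\chi_1,\dots,\chi_k)$. For an orbit $\tau\in\mathcal P_n$ through $x$, let
\[
\lambda(\tau)=(\lambda_1(\tau),\dots,\lambda_k(\tau)),\qquad |\lambda_1(\tau)|\le\dots\le|\lambda_k(\tau)|,
\]
be the eigenvalues of the differential $(f^n)'(x)$, with ties broken arbitrarily. Taken coordinatewise, they give $\log|\lambda(\tau)|\in\R^k$ and $\hat\lambda(\tau)\in(\mathbb S^1)^k$. Orbits with a zero eigenvalue are not counted. For $u\in\R^k$, a product $I$ of $k$ bounded intervals and a product $S$ of $k$ arcs, all of positive length, we study
\[
\pi(n,u,I,S):=\#\{\tau\in\mathcal P_n:\log|\lambda(\tau)|-n\chi-u\in I\text{ and }\hat\lambda(\tau)\in S\}.
\]

\begin{theorem}\label{intro}
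Let $k,d\ge2$, and let $f$ be an endomorphism of $\PP^k$ of degree $d$. Suppose that the real and imaginary parts of its coefficients are algebraically independent over $\Q$. Then
\[
\chi_1<\chi_2<\dots<\chi_k,
\]
and there is a positive definite matrix $\Sigma$ such that, for all $I$ and $S$,
\[
\pi(n,0,I,S)\sim\frac{\ell(I)\nu(S)}{(2\pi)^{k/2}\sqrt{\det\Sigma}}\;\frac{d^{kn}}{n^{1+k/2}},\qquad\text{as }n\to\infty.
\]
In particular, this holds for Lebesgue almost every $f$.
\end{theorem}

Theorem \ref{main} below is uniform in $u$ and replaces the arithmetic hypothesis by dynamical ones. Apart from a condition on one periodic orbit, the only obstructions it leaves are algebraic. Sharp and Stylianou also allow slowly shrinking windows and other centres than $n\chi$. We do not treat these refinements.

Briend and Duval \cite{BD1} proved that repelling periodic points equidistribute, and De Th\'elin, Dinh and Kaufmann \cite{DDK} obtained an exponential rate. The closest earlier result on eigenvalues is the law of large numbers of Berteloot, Dupont and Molino \cite{BDM}, who recover the exponents as averages over repelling cycles. Limit theorems for scalar observables are proved in \cite{Du}, which includes the logarithm of the Jacobian, and in \cite{BiD}. Li and Shi \cite{LS} treat a scalar analogue of \eqref{ss} for expanding Thurston maps. To our knowledge, the simplicity of the exponents for almost every $f$ is new, as are the limit law for the eigenvalues and the equidistribution of their arguments.

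The proof codes all but an exponentially small proportion of the periodic orbits by words in independent holomorphic contractions. This uses the inverse branches of \cite{BD2,DS} and a version of the nice sets of \cite{Do,PR}; a different inducing scheme on $\PP^k$ appears in \cite{SUZ}. The derivative cocycle need not be fibre-bunched, so the simplicity criteria of Bonatti--Viana and Avila--Viana \cite{BV,AV} do not apply. We adapt their ideas of pinching and twisting, with finite-dimensional spaces of holomorphic forms in place of holonomy maps. Twisting is obtained by showing that a local invariant structure must be algebraic; see \cite{DFG,JX} for results of this kind in one variable. Our non-arithmeticity argument expands multipliers along a homoclinic orbit, in the spirit of \cite{Be,EvS,JX}; see also \cite{OS}. The spectral part follows Le Page \cite{LP,BQ}.

\section{Endomorphisms of projective space}

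Let $\mu$ be the equilibrium measure of $f$ and let $J$ be its support. Write $\PC$ for the union of the images of the critical hypersurface under $f^n$, $n\ge1$. The map is \emph{postcritically finite} if $\PC$ is algebraic. An \emph{inverse branch of order $n$} is a holomorphic map $g$ on a connected open set with $f^n\circ g=\mathrm{id}$. Its \emph{truncation} of order $i\le n$ is $f^{n-i}\circ g$. Distinct branches of the same order on the same set have disjoint images. The letters $C$ and $c$ denote positive constants which may change from line to line.

We use the following facts, for which see \cite{BD1,BD2,DNS} and the survey \cite{DS}.
\begin{itemize}
\item[(F1)] The measure $\mu$ is mixing, satisfies $f^*\mu=d^k\mu$, and gives no mass to proper analytic subsets of connected open sets. It gives mass $O(\e^c)$ to the $\e$-neighbourhood of an algebraic hypersurface.
\item[(F2)] If no non-empty proper algebraic set $\mathcal E$ satisfies $f^{-1}(\mathcal E)=\mathcal E$, then $d^{-kn}(f^n)^*\delta_x\to\mu$ for every $x$. This is the case for Zariski generic $f$.
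\item[(F3)] The map $f^n$ has at most $1+d^n+\dots+d^{kn}$ fixed points. Of these, $(1+o(1))d^{kn}$ are repelling and lie in $J$.
\item[(F4)] Let $\e>0$. Every point outside $\PC$ is the centre of a ball on which, for large $n$, at least $(1-\e)d^{kn}$ inverse branches of order $n$ are defined and have images of diameter $O(d^{-n/2})$. Likewise, for a straight segment disjoint from $\PC$, at least $(1-\e)d^{kn}$ of its lifts by $f^n$ have diameter $O(d^{-n/2})$.
\end{itemize}

By a \emph{web} we mean a rational assignment, to a general point $x\in\PP^k$, of a non-empty finite set of $r$-dimensional subspaces of $T_x\PP^k$, where $0<r<k$. Thus a singular holomorphic foliation is a web. Our hypotheses are as follows.
\begin{itemize}
\item[(H1)] No non-empty proper algebraic set $\mathcal E$ satisfies $f^{-1}(\mathcal E)=\mathcal E$.
\item[(H2)] The map $f$ is not postcritically finite, and no iterate of $f$ preserves a web.
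\item[(H3)] There is a repelling periodic point $p\in J\setminus\PC$ whose $k$ eigenvalues and their $k$ complex conjugates are multiplicatively independent.
\end{itemize}
Write $G_\Sigma$ for the centred Gaussian density with covariance $\Sigma$.

\begin{theorem}\label{main}
Let $f$ be an endomorphism of $\PP^k$ of degree $d\ge2$ which satisfies \textup{(H1)--(H3)}. Then $\chi_1<\dots<\chi_k$, and there is a positive definite matrix $\Sigma$ such that, for all $I$ and $S$,
\[
\pi(n,u,I,S)=\frac{d^{kn}}{n}\Big(\ell(I)\nu(S)\,G_{n\Sigma}(u)+o(n^{-k/2})\Big),\qquad\text{as }n\to\infty,
\]
uniformly in $u\in\R^k$.
\end{theorem}

Summing over $O(n^{k/2})$ unit cubes, and using (F3), gives the following.

\begin{corollary}
If $\tau$ is chosen uniformly from $\mathcal P_n$, then $\big((\log|\lambda(\tau)|-n\chi)/\sqrt n,\ \hat\lambda(\tau)\big)$ converges in law to $G_\Sigma\,\ell\times\nu$.
\end{corollary}

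Theorem \ref{intro} follows from Theorem \ref{main} and the next result, which is proved in Section \ref{sec:generic}.

\begin{proposition}\label{generic}
The maps in Theorem \ref{intro} satisfy \textup{(H1)--(H3)}.
\end{proposition}

\begin{remark}
Some hypotheses are needed. Latt\`es maps and symmetric products of a rational map have all their exponents equal. There are also open sets of real maps with $J\subset\PP^k(\R)$. For these the multipliers in $J$ are real matrices, and their holonomies cannot equidistribute.
\end{remark}

\section{Thermodynamic formalism for endomorphisms}

In this section and the next we assume (H1)--(H3). Our aim here is to describe the periodic orbits by a random product of contractions and to estimate the associated transfer operators.

\subsection{A Markov structure}
Let $m_0$ be the period of $p$. By (H3) and Poincar\'e's linearisation theorem, there are coordinates in which $p=0$ and the local inverse of $f^{m_0}$ is
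\[
\Lambda=\diag(\alpha_1,\dots,\alpha_k),\qquad 1>|\alpha_1|>\dots>|\alpha_k|.
\]
Let $B$ be a small ball about $p$, rescaled to be the unit ball, and put $\theta_0=|\alpha_1|^{1/m_0}$. Choose a Hermitian metric on $\PP^k$ which is Euclidean on $B$, and for which the branch of order $i$ along the orbit of $p$ has derivative at most $\theta_0^i$ on $B$. To do so, transport the Euclidean metric to the other points of the cycle and rescale it.

\begin{lemma}\label{regular}
For each $\e>0$ there are a ball about $p$ and a family of inverse branches on it, called \emph{regular}, with the following properties. The family is closed under truncation, and its members of order $n$ satisfy $\|g'\|\le Cd^{-n/4}$. Their number is $\varrho_nd^{kn}$, where $\varrho_n$ decreases exponentially fast to a limit which is at least $1-\e$.
\end{lemma}

\begin{proof}
Let (F4) hold with $\e/2$ on the ball of radius $3R$ about $p$. Let $B_n$ be the ball of radius $R(1+1/n)$, and fix a large $n_0$. A branch $g$ of order $n\ge n_0$ is regular if it is defined on $B_n$, satisfies $\|g'\|\le d^{-n/4}$ there and, when $n>n_0$, has a regular truncation of order $n-1$. Truncations of these branches are also regular. By (F4) and Cauchy's estimates, $\varrho_{n_0}\ge1-\e/2$.

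Consider the regular branches of order $n\ge n_0$. The sets $g(B_n)$ are disjoint and have measure $d^{-kn}\mu(B_n)$. By (F1), at most $Ce^{-cn}d^{kn}$ of them contain a critical value of $f$. Each of the others has $d^k$ lifts $h$ defined on $B_n$. These have images of small diameter, because $f$ is finite. If $\Omega$ is the Fubini--Study form, then
\[
\sum_h\int_{B_n}h^*\Omega\wedge\Omega^{k-1}\le\int\Omega\wedge(f^{n+1})^*\Omega^{k-1}=d^{(k-1)(n+1)}.
\]
By the sub-mean inequality in a chart, $\sup_{B_{n+1}}\|h'\|^2$ is at most $Cn^{4k}$ times the term of index $h$. So at most $Cn^{4k}d^{-n/2}d^{kn}$ lifts fail to be regular. Hence $\varrho_n-\varrho_{n+1}\le Ce^{-cn}$, with constants independent of $n_0$.
\end{proof}

Fix $\theta$ with $\max(\theta_0,d^{-1/4})<\theta<1$. Call a branch on $B$ \emph{admissible} if, for each $i$, its truncation of order $i$ has derivative at most $\theta^i$ on $B$. Let $\Gamma$ be the set of admissible branches with $g(B)\subset B$. It contains $\Lambda$ and the identity. Two properties are immediate.
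\begin{itemize}
\item[(A1)] If $h$ is admissible and $g\in\Gamma$, then $hg$ is admissible. In particular, $\Gamma$ is a semigroup.
\item[(A2)] For each $\e$ there is an $N$ such that $g\Lambda^N$ is admissible for every regular $g$.
\end{itemize}

Choose a non-periodic point $x_*\in J\cap\frac14B$. Let $V_0$ and $V_1$ be the balls about $x_*$ of radii $r_0$ and $2r_0$. We take $r_0$ so small that $\overline{V_1}$ misses the orbit of $p$, and that every admissible $g$ of order $n\ge1$ with $g(V_1)\cap V_1\ne\emptyset$ satisfies
\begin{equation}\label{contract}
n\ge2,\qquad\theta^n\le1/10,\qquad g(B)\subset\tfrac12B.
\end{equation}

\begin{lemma}\label{nice}
There is an open set $V$, with $V_0\subset V\subset V_1$, such that every admissible $g$ with $g(V)\cap V\neq\emptyset$ satisfies $g(V)\subset V$.
\end{lemma}

\begin{proof}
Let $V$ be the component containing $V_0$ of the union of the sets $g(V_0)$, with $g$ admissible. We claim that a connected finite union of such sets, one of which is $V_0$, lies in $V_1$. We use induction on the largest order that occurs.

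Remove $V_0$ from the list, and let $U$ be a component of the union of the other sets. It meets $V_0$. Let $g$ have the least order $i\ge1$ among the branches contributing to $U$. By induction, $f^i(U)\subset V_1$. Since $g(V_1)$ is a component of $f^{-i}(V_1)$, we get $U\subset g(V_1)$. By \eqref{contract} this set has diameter less than $r_0$. The claim follows, and so $V\subset V_1$.

By (A1), $g(V)$ is a connected union of sets $h(V_0)$ with $h$ admissible. It therefore lies in $V$ as soon as it meets $V$.
\end{proof}

Let $\Gamma_V$ be the semigroup of admissible branches of positive order with $g(V)\subset V$. Let $\{g_a\}_{a\in\mathcal A}$ be its indecomposable elements, and let $m_a$ be the order of $g_a$. If an element of $\Gamma_V$ factors in $\Gamma_V$ at two different orders, then the piece between them is admissible, and lies in $\Gamma_V$ by Lemma \ref{nice}. Thus $\Gamma_V$ is free on the alphabet $\mathcal A$.

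For a word $w=(a_1,\dots,a_q)$, write $g_w=g_{a_q}\circ\dots\circ g_{a_1}$ and $m_w=\sum m_{a_i}$. Let $x_w$ be the fixed point of $g_w$, and let $\lambda(w)$ be the ordered eigenvalues of $g_w'(x_w)^{-1}$.

\begin{proposition}\label{coding}
\begin{enumerate}
\item The numbers $\Prob(a)=d^{-km_a}$ sum to one, $\Prob(m_a>n)\le Ce^{-cn}$, and the $m_a$ have greatest common divisor one.
\item The normalised restriction $\mu_V$ of $\mu$ to $V$ is stationary for the random product of the $g_a$ with law $\Prob$. The Lyapunov exponents of this product are $-\bar m\chi_i$, where $\bar m=\E\,m_a$.
\item Let $\E_q$ denote expectation over words of $q$ independent letters. For every bounded function $F$,
\begin{equation}\label{count}
\sum_{\tau\in\mathcal P_n}F(\lambda(\tau))=d^{kn}\sum_{q\ge1}\frac1q\,\E_q\big[\mathbf 1_{m_w=n}F(\lambda(w))\big]+O\big(\|F\|_\infty d^{kn}e^{-cn}\big).
\end{equation}
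\end{enumerate}
\end{proposition}

\begin{proof}
Consider full orbits $(x_j)_{j\in\mathbb Z}$, distributed according to the natural extension of $\mu$. Given $x_j$, the past is the Markov chain which picks one of the $d^k$ preimages at random. Call $j$ a \emph{renewal} if $x_j\in V$ and, for every $n$, an admissible branch of order $n$ sends $x_j$ to $x_{j-n}$. Given $x_j\in V$, this has a probability $\varrho$ which does not depend on $x_j$. By (A2), $\varrho>0$.

By (A1) and Lemma \ref{nice}, two consecutive renewals are joined by some $g_a$. Conversely, if $x_0\in V$, $x_{-m_a}=g_a(x_0)$ and $-m_a$ is a renewal, then $0$ is the next renewal. So, given $x_0$ and a renewal at $0$, the preceding letter is $a$ with probability $d^{-km_a}\varrho/\varrho$. Poincar\'e recurrence gives $\sum\Prob(a)=1$, and the letters read backwards are independent. The induced measure on the set of orbits with a renewal at $0$ is invariant, so $\mu_V$ is stationary. Oseledets' theorem for the natural extension now gives (2). By mixing, both $0$ and $-n$ are renewals with positive probability for all large $n$. Hence $\gcd(m_a)=1$.

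For the tail, (F2) and compactness give an $N_1$ such that every point has a preimage in $V$ of order at most $N_1$. So the backward chain enters $V$ after a time with a uniform exponential tail. At that moment, test whether it goes on to follow $\Lambda^N$ and then regular branches, as in (A2). The test succeeds with a fixed positive probability, and then we have found a renewal. Otherwise it fails at a stopping time which, by Lemma \ref{regular}, has an exponential tail, and we start again. The number of attempts is geometric. Hence the probability of no renewal in $[-n,-1]$ is $O(e^{-cn})$, which completes (1).

By (2), the closure of every $\Gamma_V$-orbit contains $J\cap V$. We fix once and for all $h_0\in\Gamma_V$ with $h_0(B)\subset V_0$. Note that $h_0\Gamma\subset\Gamma_V$.

Suppose that the cyclic word $w$ contains the word of $h_0$. Then the points of the orbit of $x_w$ at the junctions between letters lie in $V$, and so they are renewals. There are no other renewals, since letters are indecomposable. The orbit therefore determines the primitive cyclic word. Thus primitive cyclic words which contain $h_0$ and have $m_w=n$ inject into $\mathcal P_n$. A primitive cyclic word of $q$ letters has $q$ representatives.

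Words with $m_w=n$ and $q\le cn$, for small $c$, have exponentially small total probability by (1). So do words with $q>cn$ which avoid $h_0$, and there are only $O(nd^{kn/2})$ proper powers. Finally, $\sum_qq^{-1}\E_q\mathbf 1_{m_w=n}$ is the coefficient of $z^n$ in $-\log(1-\E z^{m_a})$, which is $1/n+O(e^{-cn})$ by (1). Comparing with (F3), we see that only $O(d^{kn}e^{-cn})$ orbits in $\mathcal P_n$ are missed.
\end{proof}

\subsection{Invariant structures}
Next we show that the derivatives of the elements of $\Gamma$ are as unconstrained as possible. By a \emph{structure} on $B$ we mean either a finite family of holomorphic fields of $r$-planes, or a holomorphic connection on the canonical bundle. Local biholomorphisms act on structures by formulae which are rational in their $2$-jets.

\begin{lemma}\label{algebraic}
A structure $\mathcal S$ on $B$ which is invariant under $\Gamma$ extends to a rational structure on $\PP^k$ which is invariant under $f^{m_0}$.
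\end{lemma}

\begin{proof}
Let $\mathfrak c$ be a polygonal loop based at $p$ and disjoint from $\PC$. We claim that $\mathcal S$ can be continued along $\mathfrak c$ and returns to itself.

Take $\e$ small compared with $\mu(\frac14B)$ divided by the number of sides, and take $n$ large. The lifts of $\mathfrak c$ by $f^n$ permute $f^{-n}(p)$. By (F2), (F4) and Lemma \ref{regular}, some lift starts in $\frac14B$, stays in $\frac12B$, and has endpoints $g(p)$ and $h(p)$ with $g$ and $h$ regular. By (A2), $g\Lambda^N$ and $h\Lambda^N$ belong to $\Gamma$. So $g^*\mathcal S=\mathcal S=h^*\mathcal S$ near $p$. Pushing $\mathcal S$ forward by $f^n$ along this lift proves the claim.

The open sets $f^{jm_0}(B)$ increase with $j$ and cover $\PP^k$, by (F2). So $F(B)=\PP^k$ for some $F=f^{jm_0}$. Let $y_1,y_2\in B$ have the same image $x\notin\PC$. Join each to $p$ by a path in $B\setminus F^{-1}(\PC)$. The germs at $x$ obtained by pushing $\mathcal S$ forward from $y_1$ and from $y_2$ are the continuations of $\mathcal S$ along the images of these paths. We may approximate those images by polygonal paths avoiding $\PC$. By the claim, the two germs agree.

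Locally $F$ is a finite branched covering. The coordinates of $F_*\mathcal S$ are meromorphic functions on its source, and we have shown that they are constant on a dense set of fibres. They descend to define a meromorphic, and hence rational, structure on $\PP^k$. This structure is invariant under $f^{m_0}$ near $p$, and so everywhere.
\end{proof}

\begin{corollary}\label{group}
The matrices $g'(y)$, for $g\in\Gamma$ and $y\in B$, generate a Zariski dense subgroup of $\GL_k(\C)$. Moreover, some $g\in\Gamma$ has non-constant Jacobian determinant.
\end{corollary}

\begin{proof}
The Zariski closure $G$ contains $\Lambda$ and hence, by (H3), the diagonal torus. Its Lie algebra $\mathfrak g$ is therefore spanned by the diagonal matrices and some elementary matrices. If $G\ne\GL_k(\C)$, then $\mathfrak ge_j$ is a proper $\mathfrak g$-invariant subspace for some basis vector $e_j$. Its $G$-orbit is finite and defines a constant $\Gamma$-invariant structure. Lemma \ref{algebraic} then contradicts (H2).

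Suppose that all the Jacobians are constant. Then $\Gamma$ preserves the connection for which $dy_1\wedge\dots\wedge dy_k$ is parallel, so $F=f^{m_0}$ preserves a rational flat connection. Let $\rho(H)$ be the residue, along an irreducible hypersurface $H$, of the logarithmic differential of a parallel volume form. It vanishes for all but finitely many $H$. If $F$ has ramification index $i_H$ along $H$, then invariance gives
\[
\rho(H)+1=i_H\big(\rho(F(H))+1\big).
\]
By (H2), some critical component $H$ of $F$ has an infinite orbit. Then $\rho(F^n(H))=0$ for large $n$, so $\rho(H)$ is a positive integer. The same then holds for every component of every $F^{-n}(H)$. There are infinitely many of these, a contradiction.
\end{proof}

\begin{lemma}\label{dense}
Let $\Phi(y,A)$ be a non-zero function which is holomorphic in $y\in B$ and is a homogeneous polynomial in the $k\times k$ matrix $A$. For every $y_0\in B$ there is $g\in\Gamma_V$ with $\Phi(g(y_0),g'(y_0))\ne0$.
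\end{lemma}

\begin{proof}
For $g\in\Gamma$ put $\Phi^g(y,A)=\Phi(g(y),g'(y)A)$. Replacing $\Phi$ by $\Phi^{h_0}$, it is enough to find $g$ in $\Gamma$. Fix the degree $\delta$, and let $\mathcal I$ be the space of such functions which vanish at $(g(y_0),g'(y_0))$ for all $g\in\Gamma$. It is invariant under $\Phi\mapsto\Phi^g$. Put $\mathcal I(y)=\{\Phi(y,\cdot):\Phi\in\mathcal I\}$, a subspace of the polynomials of degree $\delta$. Left multiplication by $g'(y)$ pulls $\mathcal I(g(y))$ back injectively into $\mathcal I(y)$.

The dimension of $\mathcal I(y)$ is maximal outside a proper analytic subset of $B$. By (F1), every $\Gamma$-orbit leaves this subset. So the dimension is constant, and $\mathcal I(y)$ is a holomorphic $\Gamma$-invariant subbundle.

Near $0$, write $\mathcal I(y)$ as the graph of a linear map from $\mathcal I(0)$ to a $\Lambda$-invariant complement. If the monomial $y^{\mathbf n}$ occurs in the Taylor series of this map, then invariance under $\Lambda$ gives $\alpha^{\mathbf n}=\alpha^{\mathbf a-\mathbf b}$ for some multi-indices with $|\mathbf a|=|\mathbf b|=\delta$. By (H3), this forces $\mathbf n=0$. Thus $\mathcal I(y)$ is constant. By Corollary \ref{group}, it is invariant under $\GL_k(\C)$. Its elements vanish at the identity matrix, so it is zero.
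\end{proof}

Let $W_r=\bigwedge^r\C^k$ and $M_g(y)=\bigwedge^rg'(y)$. We write $M_w$ for $M_{g_w}$, and $r$ will be clear from the context. Since $W_r$ is an irreducible representation, Lemma \ref{dense} has the following consequence.
\begin{equation}\label{forms}
\text{No non-zero holomorphic $r$-form on $B$ vanishes on a $\Gamma_V$-orbit in $B\times\PP(W_r)$.}
\end{equation}
For $g=g_w$, put $\kappa_r(g)=(\lambda_1(w)\cdots\lambda_r(w))^{-1}$. This is an eigenvalue of $M_w(x_w)$ of largest modulus. Write $\kappa(w)=\kappa(g)=(\kappa_1(g),\dots,\kappa_k(g))$.

\begin{lemma}\label{twist}
There is $h\in h_0\Gamma$ such that no minor of $h'(0)$ vanishes and the following holds. If $\zeta$ is a unitary character of $(\C^*)^k$, $s\in\R$, and $e^{isN}\zeta(\kappa(h\Lambda^N))$ takes finitely many values as $N$ varies, then $\zeta$ is trivial.
\end{lemma}

\begin{proof}
By Corollary \ref{group}, some $h_1\in h_0\Gamma$ has non-constant Jacobian. The Jacobians of $h_1$ and $h_2=h_1\Lambda$ then have non-constant ratio. By Lemma \ref{dense}, there is $g$ such that, for $i=1,2$, the point $h_ig(0)$ has no zero coordinate and $(h_ig)'(0)$ has no zero minor. At least one of $h_1g$ and $h_2g$ has non-constant Jacobian. Call it $h$.

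For small $t\in\C^k$, put $\Delta(t)=\diag(t_1,t_1t_2,\dots,t_1\cdots t_k)$, and let $x(t)$ be the fixed point of $h\circ\Delta(t)$. Dividing $\bigwedge^r\Delta(t)$ by its first entry gives a diagonal matrix. Its entries are $1$, then $t_{r+1}$ if $r<k$, and then monomials of higher degree. So $\kappa_r(h\circ\Delta(t))$ is a monomial in $t$ times a holomorphic function $\Phi_r(t)$ with $\Phi_r(0)\neq0$.

Let $(c_{ij})$ be the matrix $\bigwedge^rh'(0)$, in the same ordering of the basis. When $t_1=0$ we have $\Delta(t)x(t)=0$. First-order perturbation of the eigenvalue $c_{11}$ therefore gives, for $2\le j\le k$,
\begin{equation}\label{deriv}
\frac{\partial\Phi_r}{\partial t_j}(0)=\begin{cases}c_{12}c_{21}/c_{11}\ne0&\text{if }j=r+1,\\0&\text{otherwise.}\end{cases}
\end{equation}

We have $\Lambda^N=\Delta(a^N)$, where $a=(\alpha_1,\alpha_2/\alpha_1,\dots,\alpha_k/\alpha_{k-1})$ and powers are taken coordinatewise. By hypothesis, $\upsilon^N\zeta(\Phi(a^N))$ takes finitely many values for some $\upsilon\in\mathbb S^1$. Since $\zeta(\Phi(a^N))$ converges, $\upsilon$ is a root of unity and $\zeta(\Phi(a^N))$ is eventually constant.

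Write $\zeta(z)=\exp(i\operatorname{Re}\sum b_r\log z_r)$ with $b_r\in\C$, and put $\Psi=\sum b_r\log\Phi_r$. Then $\operatorname{Re}\Psi(a^N)=\operatorname{Re}\Psi(0)$ for large $N$. By (H3), the non-constant monomials in $a$ have distinct moduli, and their arguments are irrational multiples of $\pi$. If $\Psi$ were non-constant, its largest such term would dominate for infinitely many $N$, which is impossible. So $\Psi$ is constant, and \eqref{deriv} gives $b_r=0$ for $r<k$.

Finally, $\Phi_k(t)=\det h'(\Delta(t)x(t))$. As $x(0)=h(0)$ has no zero coordinate, the points $\Delta(t)x(t)$ cover an open set. Hence $\Phi_k$ is non-constant, and $b_k=0$.
\end{proof}

\subsection{Lyapunov exponents}
Put $\gamma_r=-\bar m(\chi_1+\dots+\chi_r)$ and $N_r(w)=\sup_B\|M_w\|$, with $\gamma_0=0$ and $N_0=1$. Note that $\|M_w(y)^{\pm1}\|\le e^{Cm_w}$, since $f$ is Lipschitz.

We use Ledrappier's invariance principle \cite{Le} in the following form. Let $A$ be a linear cocycle over a two-sided Bernoulli shift, with $\log\|A^{\pm1}\|$ integrable and all exponents equal. If $A$ depends only on the future, then so does every invariant measurable family of probability measures on the projective fibres. The same holds with time reversed. The complex case follows from the real case by lifting measures in a circle-invariant way.

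\begin{proposition}\label{simple}
We have $\chi_1<\dots<\chi_k$. Moreover, for each $r$, both $q^{-1}\E_q\log N_r(w)$ and $q^{-1}\E_q\log\|M_w(y)v\|$ tend to $\gamma_r$. The second limit is uniform over $y\in\frac12\overline B$ and unit vectors $v\in W_r$.
\end{proposition}

\begin{proof}
Let $\omega=(a_i)_{i\in\mathbb Z}$ be a sequence of independent letters, and let $T$ be the shift. The \emph{past} is $(a_i)_{i\le0}$ and the \emph{future} is $(a_i)_{i\ge1}$. The past determines the point $x(\omega)=\lim g_{a_0}g_{a_{-1}}\cdots g_{a_{-n}}(0)$, whose law is $\mu_V$. Write $w_n=(a_1,\dots,a_n)$ and $x_n=g_{w_n}(x(\omega))$. Let $\mathcal M_{n,i}$ be the cocycle on $W_r$ from time $i$ to time $n$ along $(x_j)$. Its top exponent is $\gamma_r$.

\emph{Step 1: growth of $N_r$.} Cut $w_n$ into blocks of $N$ letters. At the start of the $i$th block $b_i$, the image of $B$ has diameter $O(10^{-iN})$. The function $\log\|M_{b_i}(\cdot)\|$ is $e^{Cm_{b_i}}$-Lipschitz on $\frac12B$, and $m_{b_i}=o(i)$ almost surely. By the ergodic theorem,
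\[
\limsup_{n\to\infty}n^{-1}\log N_r(w_n)\le N^{-1}\E\log\|\mathcal M_{N,0}\|.
\]
Letting $N\to\infty$, we get $n^{-1}\log N_r(w_n)\to\gamma_r$ almost surely. By Kingman's theorem the expectations also converge.

\emph{Step 2: a space of forms.} Let $E(\omega)\subset W_r$ be the top Oseledets space, which depends only on the past. Let $\Pi_i$ be the projection onto $E(T^i\omega)$ along the other Oseledets spaces. Define $R_i(y)$ by
\[
M_{w_{i+1}}(y)=\mathcal M_{i+1,i}M_{w_i}(y)+R_i(y).
\]
By Step 1 and Cauchy's estimates, $\sup_B\|R_i\|\le10^{-i}e^{i\gamma_r+o(i)}$. So the series
\[
H(y)=\Pi_0+\sum_{i\ge0}\big(\mathcal M_{i+1,0}|_{E(\omega)}\big)^{-1}\Pi_{i+1}R_i(y)
\]
converges to a bounded holomorphic family of linear maps $W_r\to E(\omega)$, with $H(x(\omega))=\Pi_0$.

Now $M_{w_n}(y)=\mathcal M_{n,0}+\sum_{i<n}\mathcal M_{n,i+1}R_i(y)$. Oseledets' theorem gives $\|\mathcal M_{n,i}(1-\Pi_i)\|\le e^{(n-i)(\gamma_r-c)+o(n)}$. It follows that
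\begin{equation}\label{asym}
M_{w_n}(y)=\mathcal M_{n,0}H(y)+O\big(e^{n(\gamma_r-c)}\big).
\end{equation}
Let $\Theta(\omega)=\{\phi\circ H:\phi\in E(\omega)^*\}$. This is a space of holomorphic $r$-forms on $B$, of the same dimension as $E(\omega)$. By \eqref{asym}, for any finite collection of pairs $(y_j,v_j)$,
\begin{equation}\label{ann}
\sum_j\psi(y_j)v_j=0\ \text{ for all }\psi\in\Theta(\omega)\iff\limsup_{n\to\infty}\frac1n\log\Big\|\sum_jM_{w_n}(y_j)v_j\Big\|<\gamma_r.
\end{equation}
This property determines $\Theta(\omega)$. Hence $\Theta(\omega)$ depends only on the future, and $g_{a_1}^*\Theta(T\omega)=\Theta(\omega)$. Evaluation at $x(\omega)$ identifies $E(\omega)$ with $\Theta(\omega)^*$. It conjugates the cocycle on $E$ to the transpose of $g_{a_1}^*$.

\emph{Step 3: simplicity.} Give $\Theta(\omega)$ the $L^2(B)$ norm. The maps $g_a^*$ are then uniformly bounded. Being measurably conjugate to the cocycle on $E$, the cocycle on $\Theta^*$ has all its exponents equal to $\gamma_r$. So the logarithm of the modulus of its determinant is integrable, and therefore so is the logarithm of the norm of its inverse.

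By compactness of the fibres there is an invariant family $\eta_\omega$ of probability measures on $\PP(E(\omega))$. We apply Ledrappier's theorem twice. It shows that $\eta_\omega$ depends only on the past, and that its image in $\PP(\Theta(\omega)^*)$ depends only on the future.

Fix a typical future, and let $\eta^+$ be this image. Let $\mathrm{ev}$ be the evaluation map from $B\times\PP(W_r)$ to $\PP(\Theta^*)$, defined where the forms in $\Theta$ do not all vanish. Then $\mathrm{ev}_*(\delta_{x(\omega)}\otimes\eta_\omega)=\eta^+$ for almost every past. Let $\bar\eta$ be the average of $\delta_{x(\omega)}\otimes\eta_\omega$. Conditioning on the last letters of the past, we obtain
\begin{equation}\label{const}
\mathrm{ev}_*g_*\bar\eta=\eta^+\qquad\text{for all }g\in\Gamma_V.
\end{equation}

By (H3), the eigenvalues of $\bigwedge^r\Lambda$ have distinct moduli. So $\Lambda^N_*\bar\eta$ converges to a measure carried by the coordinate axes over $0$. The map $h$ of Lemma \ref{twist} sends these points into the basin, under $\Lambda$, of $z_*=(0,[e_1\wedge\dots\wedge e_r])$. Hence $\delta_{z_*}$ is a limit of measures $(\Lambda^{N'}h\Lambda^N)_*\bar\eta$.

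By \eqref{const}, $\eta^+$ is then the Dirac mass at $\mathrm{ev}(gz_*)$, for every $g\in h_0\Gamma$ for which this point is defined. If $\dim\Theta\ge2$, some non-zero $\psi\in\Theta$ therefore vanishes on $h_0\Gamma z_*$. Then $h_0^*\psi$ contradicts \eqref{forms}. Thus $\dim E=1$, which for $r<k$ says that $\chi_r<\chi_{r+1}$.

\emph{Step 4: uniformity.} We argue as in \cite{FK}. The upper bound follows from Step 1. If the lower bound failed, averaging along a sequence of starting points would give a stationary measure on $\frac12\overline B\times\PP(W_r)$ with mean growth rate less than $\gamma_r$. We may take it to be ergodic. By the ergodic theorem, Fubini's theorem and \eqref{ann}, the forms in $\Theta$ would vanish on its support for almost every future. The support is $\Gamma_V$-invariant, so this contradicts \eqref{forms}.
\end{proof}

The semigroup $\Gamma_V$ acts on the compact space $X=\frac12\overline B\times\prod_{r=1}^k\PP(W_r)$, and $g_w$ is $e^{Cm_w}$-Lipschitz there. On $\PP(W_r)$ we use the distance $\|v\wedge\tilde v\|$ between unit representatives.

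\begin{lemma}\label{ld}
For each $\e>0$ and each unit vector $v\in W_r$, the inequalities
\begin{equation}\label{dev}
e^{q(\gamma_r-\e)}\le\|M_w(y)v\|\le N_r(w)\le e^{q(\gamma_r+\e)}
\end{equation}
hold outside an event of probability $O(e^{-cq})$, uniformly in $y\in\frac12\overline B$ and $v$. For all small $\beta>0$ and all $z,\tilde z\in X$,
\begin{equation}\label{avg}
\E_q\dist(g_wz,g_w\tilde z)^\beta\le Ce^{-cq}\dist(z,\tilde z)^\beta.
\end{equation}
\end{lemma}

\begin{proof}
Choose $N$ so that the two expectations in Proposition \ref{simple}, for $q=N$, are within $N\e/2$ of $N\gamma_r$. The logarithms there are $O(m_w)$, and $m_w$ has an exponential moment. So, for small $\beta$,
\[
\E_NN_r(w)^\beta\le e^{\beta N(\gamma_r+2\e/3)},\qquad\E_N\|M_w(y)v\|^{-\beta}\le e^{-\beta N(\gamma_r-2\e/3)}.
\]
Multiplying over blocks and using Markov's inequality gives \eqref{dev}.

Now let $r<k$. Comparing singular values gives
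\begin{equation}\label{wedge}
\big\|\textstyle\bigwedge^2M_w(y)\big\|\le N_{r-1}(w)N_{r+1}(w).
\end{equation}
So $M_w(y)$ multiplies the distance between $[v]$ and $[\tilde v]$ by at most
\[
\frac{N_{r-1}(w)N_{r+1}(w)}{\|M_w(y)v\|\,\|M_w(y)\tilde v\|}.
\]
By Proposition \ref{simple}, $\gamma_{r-1}+\gamma_{r+1}<2\gamma_r$. Hence, for large $N$ and small $\beta$, the $\beta$th moment of this factor over words of $N$ letters is at most some $\vartheta<1$.

Let $D_i$ be the $\beta$th moment of the distance in $\PP(W_r)$ after $iN$ letters. The base points are then within $10^{-iN}\dist(z,\tilde z)$ of each other. So $D_{i+1}\le\vartheta D_i+C10^{-\beta iN}\dist(z,\tilde z)^\beta$, and \eqref{avg} follows.
\end{proof}

\subsection{Transfer operators and decay estimates}
Fix a small $\beta$. Let $\widetilde X=\frac12\overline B\times\prod_r(W_r\setminus\{0\})$, on which $(\C^*)^k$ acts by scaling the vectors. Call a point $(y,v_1,\dots,v_k)$ a \emph{unit point} if $\|v_r\|=1$ for all $r$.

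For a unitary character $\zeta$ of $(\C^*)^k$, let $\mathcal B_\zeta$ be the space of functions $\psi$ on $\widetilde X$ which satisfy $\psi(t\cdot z)=\zeta(t)\psi(z)$ and are $\beta$-H\"older on the unit points. We give it the H\"older norm on the unit points, and define
\[
\mathcal L_{s,\zeta}\psi(z)=\sum_{a\in\mathcal A}\Prob(a)e^{ism_a}\psi(g_az).
\]
Restriction to unit points identifies the spaces belonging to characters in the same connected component. Since $m_a$ has an exponential moment, $\mathcal L_{s,\zeta}$ is then bounded and analytic in $(s,\zeta)$. When $\zeta(t)=\prod|t_r|^{ib_r}$, we write $\xi=(s,b)\in\R^{1+k}$.

Let $L$ be the greatest common divisor of the differences between the $m_a$. These differences are not all zero, since $m_a\ge2$ and $\gcd(m_a)=1$. The common residue $m_*$ of the $m_a$ modulo $L$ is coprime to $L$.

\begin{proposition}\label{decay}
\begin{enumerate}
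\item If $|s|\le\pi/L$ and $(s,\zeta)\ne(0,1)$, then $\mathcal L_{s,\zeta}$ has spectral radius less than one.
\item For small $\xi$ there are a nowhere vanishing eigenfunction $\psi_\xi$ and a functional $\phi_\xi$, depending analytically on $\xi$, such that $\phi_\xi(\psi_\xi)=1$ and
\[
\mathcal L_{s,\zeta}^q\psi=e^{qP(\xi)}\phi_\xi(\psi)\psi_\xi+O(e^{-cq}\|\psi\|).
\]
Here $P(\xi)=i\xi\cdot(\bar m,\gamma_1,\dots,\gamma_k)-\frac12Q(\xi)+O(|\xi|^3)$, where $Q$ is a positive definite quadratic form.
\end{enumerate}
\end{proposition}

\begin{proof}
By \eqref{avg}, the iterates $\mathcal L_{0,1}^q$ converge exponentially fast in norm to integration against the unique stationary measure $\eta$ on $X$. Perturbation theory \cite{HH} gives (2), apart from the positivity of $Q$. The mean is identified by Proposition \ref{simple}.

Let $z$ and $\tilde z$ be unit points at distance $\delta$. We can write $g_wz=t\cdot z_1$ and $g_w\tilde z=\tilde t\cdot\tilde z_1$, where $z_1$ and $\tilde z_1$ are unit points whose distance is comparable to that of their images in $X$, and $|t_r/\tilde t_r-1|\le e^{Cm_w}\delta$. With \eqref{avg}, this gives the Lasota--Yorke inequality
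\[
\|\mathcal L_{s,\zeta}^q\psi\|\le Ce^{-cq}\|\psi\|+C_q\|\psi\|_\infty.
\]
By Hennion's theorem \cite{HH}, the essential spectral radius is less than one. So if (1) fails, then $\mathcal L_{s,\zeta}\psi=e^{i\sigma}\psi$ for some $\psi\ne0$ and $\sigma\in\R$. Since $|\psi|\le\mathcal L_{0,1}^q|\psi|\to\int|\psi|\,d\eta$, the modulus $|\psi|$ equals its maximum on $\operatorname{supp}\eta$. By strict convexity,
\begin{equation}\label{cob}
e^{ism_w}\psi(g_wz)=e^{i\sigma q}\psi(z)\ne0
\end{equation}
for all words $w$ of $q$ letters and all $z$ lying over $\operatorname{supp}\eta$.

We show that \eqref{cob} forces $\zeta=1$ and $s\in(2\pi/L)\mathbb Z$. By Lemma \ref{dense}, the support of $\eta$ contains a point at which the first coordinate of every $v_r$ is non-zero. For large $N$, this point is attracted under $h\Lambda^N$ to the fixed point given by the leading eigenvectors. That fixed point therefore lies in the support, and there \eqref{cob} reads
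\[
e^{ism_w}\zeta(\kappa(w))=e^{i\sigma q},\qquad\text{where }g_w=h\Lambda^N.
\]
The number $q$ of letters of $h\Lambda^N$ is bounded in $N$, because $\overline V$ misses the orbit of $p$. By Lemma \ref{twist}, $\zeta=1$.

Now $\psi(z)/\psi(\tilde z)=\psi(g_wz)/\psi(g_w\tilde z)$ on the support of $\eta$. By \eqref{avg}, $\psi$ is constant there. Hence $e^{ism_a}=e^{i\sigma}$ for all $a$, and $s\in(2\pi/L)\mathbb Z$. This proves (1).

Finally, let $Y(a,z)=(m_a,\log\|M_a(y)v_1\|,\dots,\log\|M_a(y)v_k\|)$ for a unit point $z$, and let $\bar Y$ be its mean. Since $\mathcal L_{0,1}$ has a spectral gap, there is a H\"older function $\varphi$ on $X$ such that $\xi\cdot(Y(a,z)-\bar Y)+\varphi(g_az)-\varphi(z)$ has mean zero in $a$ for each $z$. The variance $Q(\xi)$ is the mean square of this martingale difference under $\Prob\times\eta$. If $Q(\xi)=0$, the difference vanishes on the support. Exponentiating gives \eqref{cob} for every real multiple of $\xi$, and so $\xi=0$.
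\end{proof}

\section{Proof of Theorem \ref{main}}

The exponents are distinct by Proposition \ref{simple}. It remains to pass from the transfer operators to eigenvalues, and then to invert the Fourier transform.

\subsection{Some auxiliary estimates}
Split a word $w$ of $q$ letters into its first $q-j$ letters $w'$ and its last $j$ letters $w''$. Here $j=\lfloor\delta q\rfloor$, with $\delta>0$ small. Fix $z_0\in X$, and let $z(w'')$ be a unit point lying over $g_{w''}z_0$.

\begin{lemma}\label{eigen}
If $\delta$ is small enough then, outside an event of probability $O(e^{-cq})$, the point $\kappa(w)^{-1}\cdot g_wz(w'')$ is within $O(e^{-cq})$ of $z(w'')$.
\end{lemma}

\begin{proof}
Write $z=z(w'')=(y,v_1,\dots,v_k)$. Each statement below holds outside an event of exponentially small probability.

Since $z$ is independent of $w'$, \eqref{avg} gives $\dist(g_{w'}z,g_{w'}z_0)\le e^{-c_0q}$, where $c_0$ does not depend on $\delta\le1/2$. Also $m_{w''}\le Cj$. For small $\delta$, we may therefore replace $g_{w'}z$ by $g_{w'}z_0$ when applying $g_{w''}$. The position changes by at most $e^{-c_0q/2}$, and the growth of each vector changes by a factor at most $2$.

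The point $g_{w'}z_0$ is independent of $w''$. Applying \eqref{avg} to $w''$, and \eqref{dev} to $w'$, $w''$ and $w$, we obtain
\[
\dist(g_wz,z)\le e^{-c_1j},\qquad\|M_w(y)v_r\|\ge e^{q(\gamma_r-\e)},\qquad N_r(w)\le e^{q(\gamma_r+\e)}.
\]
Here $c_1\in(0,1)$ is fixed, and we take $\e$ much smaller than $c_1\delta$.

Fix $r$, and put $v=v_r$, $M=M_w(x_w)$ and $t=\langle M_w(y)v,v\rangle$. Both $x_w$ and $y$ lie in $g_{w''}(B)$. So Cauchy's estimates give $\|M-M_w(y)\|\le C10^{-j}N_r(w)$. Together with \eqref{wedge}, this yields
\[
\|Mv-tv\|\le Ce^{-c_1j}|t|,\qquad\|M\|\le Ce^{2\e q}|t|,\qquad\big\|\textstyle\bigwedge^2M\big\|\le e^{-c_2q}|t|^2,
\]
where $c_2>0$ depends only on the gaps between the exponents.

By the last bound, $M$ is within $Ce^{-c_2q}|t|$ of a matrix $R$ of rank one. Applying $R^2=(\tr R)R$ to $v$ gives $|\tr R-t|\le Ce^{2\e q-c_1j}|t|$. All eigenvalues of $M$ except the largest have modulus at most $\|\bigwedge^2M\|^{1/2}$. Hence $\kappa_r(w)=t(1+O(e^{-cq}))$, and the lemma follows.
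\end{proof}

Define $Z_q(s,\zeta)=\E_q\big[e^{ism_w}\zeta(\kappa(w))\big]$.

\begin{proposition}\label{char}
For $\xi$ near zero, $Z_q(s,\zeta)=e^{qP(\xi)}+O(e^{-cq})$. On every compact set of pairs $(s,\zeta)\ne(0,1)$ with $|s|\le\pi/L$, we have $Z_q(s,\zeta)=O(e^{-cq})$.
\end{proposition}

\begin{proof}
For each unit point $z$, choose $\psi^z\in\mathcal B_\zeta$ with $\psi^z(z)=1$ and with norm bounded independently of $z$. One choice, for $z=(y,v_1,\dots,v_k)$, is
\[
\psi^z(\tilde y,\tilde v_1,\dots,\tilde v_k)=\zeta\big(\langle\tilde v_1,v_1\rangle,\dots,\langle\tilde v_k,v_k\rangle\big)\prod_r\frac{|\langle\tilde v_r,v_r\rangle|}{\|\tilde v_r\|}.
\]
By Lemma \ref{eigen}, we may replace $\zeta(\kappa(w))$ by $\psi^z(g_wz)$, where $z=z(w'')$. Averaging over $w'$ first gives
\[
Z_q(s,\zeta)=\E_j\Big[e^{ism_{w''}}\,\mathcal L_{s,\zeta}^{q-j}(\psi^z\circ g_{w''})(z)\Big]+O(e^{-cq}).
\]
We have $\E_j\|\psi^z\circ g_{w''}\|\le C\,\E_je^{C\beta m_{w''}}\le C^j$. Taking $\delta$ small, the second assertion follows from Proposition \ref{decay}(1).

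For the first, choose instead $\psi^z=\psi_\xi/\psi_\xi(z)$. By Proposition \ref{decay}(2), the right-hand side is, up to $O(e^{-cq})$,
\[
e^{(q-j)P(\xi)}\,\phi_\xi\big(\E_j[e^{ism_{w''}}\psi_\xi\circ g_{w''}]\big)=e^{(q-j)P(\xi)}\phi_\xi(\mathcal L_{s,\zeta}^j\psi_\xi)=e^{qP(\xi)}.\qedhere
\]
\end{proof}

\subsection{Approximation argument}
Let $\varphi$ be an integrable function on $\R^k$ whose Fourier transform is Lipschitz and compactly supported. Let $\mathbf e$ be a character of $(\mathbb S^1)^k$, and put
\[
F(\lambda)=\varphi(\log|\lambda|-n\chi-u)\,\mathbf e(\hat\lambda),\qquad\bar F=\int\varphi\,d\ell\int\mathbf e\,d\nu.
\]
The map from $\kappa(w)$ to $\lambda(w)$ is an automorphism of $(\C^*)^k$. The vector $(m_w-q\bar m,\ \log|\lambda(w)|-m_w\chi)$ is the image of $(m_w,\log|\kappa(w)|)-q(\bar m,\gamma_1,\dots,\gamma_k)$ under an invertible linear map. Let $\widetilde Q$ be the positive definite covariance matrix obtained from $Q$ by this map.

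The event $m_w=n$ is empty unless $qm_*\equiv n\pmod L$. In that case
\[
\mathbf 1_{m_w=n}=\frac L{2\pi}\int_{-\pi/L}^{\pi/L}e^{is(m_w-n)}\,ds.
\]
Apply Fourier inversion to $\varphi$ as well, and use Proposition \ref{char}. Frequencies away from the origin contribute $O(e^{-cq})$, and this accounts for all of them if $\mathbf e\ne1$. Near the origin, replacing $e^{qP(\xi)}$ by its Gaussian approximation and $\hat\varphi$ by $\hat\varphi(0)$ changes the integrand by $O((q|\xi|^3+|\xi|)e^{-cq|\xi|^2})$. Hence, uniformly in $n$ and $u$,
\begin{equation}\label{llt}
\E_q\big[\mathbf 1_{m_w=n}F(\lambda(w))\big]=L\,\bar F\,G_{q\widetilde Q}(n-q\bar m,u)+O(q^{-1-k/2}).
\end{equation}

We insert this in \eqref{count}. Since $m_a$ has an exponential moment, the terms with $|q-n/\bar m|>n^{3/5}$ contribute less than any power of $1/n$ to the sum over $q$. The remaining $q$ run through one residue class modulo $L$, and the errors in \eqref{llt} contribute $O(n^{-7/5-k/2})$. The main terms form a Riemann sum, with step $L\bar m$, in the first variable of the Gaussian. Let $\Sigma$ be $1/\bar m$ times the lower $k\times k$ block of $\widetilde Q$. This matrix is positive definite, and
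\begin{equation}\label{smooth}
\sum_{\tau\in\mathcal P_n}F(\lambda(\tau))=\frac{d^{kn}}n\Big(\bar F\,G_{n\Sigma}(u)+o(n^{-k/2})\Big),
\end{equation}
uniformly in $u$.

Finally, the indicator function of $I\times S$ lies between two finite linear combinations of functions $\varphi\otimes\mathbf e$ whose integrals are arbitrarily close. To see this, first approximate it from above and below by smooth functions. Then smooth these by band-limited kernels, and absorb the error in a small multiple of a positive band-limited function comparable to $(1+|x|)^{-k-2}$. Since $n^{k/2}G_{n\Sigma}$ is bounded, \eqref{smooth} gives Theorem \ref{main}. \qed

\section{Proof of Proposition \ref{generic}}\label{sec:generic}

Call an endomorphism of degree $d$ \emph{generic} if its coefficients are algebraically independent over $\Q$. Generic maps are dense, and any two of them are related by an automorphism of the field $\C$. An algebraic property of one generic map therefore holds for all. In particular, (H1) follows from (F2). For $k\ge2$, Fakhruddin \cite{Fa} proved that a generic map has no preperiodic hypersurface, so it is not postcritically finite.

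For the other conditions we use the following maps. Let $P:\C^k\to\C^k$ be a polynomial map of degree $d$ which extends to $\PP^k$ and has $d^k$ simple zeros $z_a$. Let $\mathbb B$ be a ball containing these zeros. For large $t$, the map $tP$ has $d^k$ inverse branches $g_a$ on $\mathbb B$, with small disjoint images inside $\mathbb B$. They satisfy
\begin{equation}\label{deep}
t\,g_a'=P'(z_a)^{-1}+O(1/t),\qquad\operatorname{Lip}(t\,g_a')=O(1/t).
\end{equation}
The same holds for all endomorphisms in a small connected neighbourhood $\mathcal U$ of $tP$. For these maps, $\mathbb B$ is disjoint from $\PC$.

\subsection{Webs}
Choose $A_0,A_1\in\GL_k(\C)$, each having eigenvalues of distinct moduli, with no common invariant subspace other than $0$ and $\C^k$. After rescaling $A_1$, there is $v\ne0$ with $(A_0+A_1)v=0$. Choose a symmetric bilinear map $\mathcal Q$ with $2\mathcal Q(v,\cdot)=A_1-A_0$. Then $A_0z+\mathcal Q(z,z)$ vanishes at $0$ and $v$, with derivatives $A_0$ and $A_1$ there. A small perturbation gives a map $P$ as above, with two zeros $z_0,z_1$ whose derivatives retain the stated properties.

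Suppose that a generic $f\in\mathcal U$ has an iterate $f^N$ which preserves a web. The points at which the web is singular, or at which two of its planes coincide, lie in a proper algebraic set. If one of them were in $\mathbb B$, all its preimages under the iterates of $f^N$ would also be such points, contradicting (F1) and (F2). So the web splits over $\mathbb B$ into holomorphic plane fields. After increasing $N$, one of them, $\mathcal D$, is preserved by $g_0^N$ and $g_1^N$.

Let $p_a$ be the fixed point of $g_a$, for $a=0,1$. Then $\mathcal D(p_a)$ is a sum of eigenlines of $g_a'(p_a)$. By \eqref{deep}, $g_a'(y)^{-1}$ acts on the Grassmannian with a Lipschitz constant $K$ independent of $t$, and it moves $\mathcal D(p_a)$ by $O(|y-p_a|/t)$. For multiples $n$ of $N$, we have $\mathcal D(y)=(g_a^n)'(y)^{-1}\mathcal D(g_a^ny)$. Since $|g_a^iy-p_a|\le C(C/t)^i$, letting $n\to\infty$ gives
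\[
\dist(\mathcal D(y),\mathcal D(p_a))\le\frac Ct\sum_{i\ge0}(CK/t)^i=O(1/t).
\]
So an invariant subspace of $P'(z_0)$ is within $O(1/t)$ of an invariant subspace of $P'(z_1)$. This is impossible for large $t$. Hence generic maps satisfy (H2).

\subsection{A non-resonant orbit}
Now take $P(z)=(z_1^d-1,\dots,z_k^d-1)$. For $f\in\mathcal U$, the iterate $f^n$ has $d^{kn}$ simple fixed points in $\mathbb B$, each depending holomorphically on $f$.

Suppose that, at a generic $f\in\mathcal U$, the eigenvalues of one of these points are algebraically dependent over $\Q$. The relation then persists throughout $\mathcal U$. In particular, it holds for the product maps $(t_i(z_i^d-1))_{i=1}^k$. For these, the $i$th eigenvalue is an algebraic function of $t_i$ alone. It is non-constant, since it tends to infinity with $t_i$. This is a contradiction.

Therefore, for every generic $f$, at least $d^{kn}$ fixed points of $f^n$ lie outside $\PC$ and have algebraically independent eigenvalues. By (F3), for large $n$, one of them is repelling and lies in $J$. Call it $p$.

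The eigenvalues of $p$ are algebraic over the field $\mathbb K$ generated by the coefficients of $f$. Under the hypothesis of Theorem \ref{intro}, $\mathbb K$ and its complex conjugate are algebraically independent over $\Q$. So the $k$ eigenvalues and their conjugates are algebraically independent, which gives (H3). \qed

\end{document}
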